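\documentclass[3p]{elsarticle}
\usepackage{amsmath,amsfonts,amsthm,amssymb,bm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand\dd{\mathrm{d}}
\newcommand\pp{\partial}
\newcommand\T{\mathbb{T}}
\newcommand\Q{\mathbb{Q}}
\newcommand\cR{\mathcal{R}}
\newcommand\cC{\mathcal{C}}

\begin{document}

\begin{frontmatter}
\title{Undecidability of global existence and impossibility of error control for reaction-diffusion equations with detailed balance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Reaction-diffusion systems with mass action kinetics and detailed balance dissipate a convex free energy, and both their analysis and their discretization rest on this fact. We prove that, in spite of this structure, no algorithm can decide whether a solution is global, and no numerical method admits a computable a priori error bound. Both statements hold for one fixed network on the circle. Its rate constants are rational, every reaction is reversible and preserves the number of molecules, and all species but one have the same diffusion coefficient. The initial data are positive trigonometric polynomials of degree one with rational coefficients. To each computer program we assign such a datum. If the program never stops, the solution blows up at time $\ln 2$. If it stops, after however many steps, the solution is global and smooth, and its answer can be read with a fixed tolerance from one concentration at time $1$. The proof combines a family of nearly singular profiles, steered by a Diophantine search, with an exact realization of these profiles by catalytic reactions.
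\end{abstract}
\end{frontmatter}

\section{Introduction}

The concentrations $\bm c=(c_1,\dots,c_N)$ of species that react and diffuse in a closed vessel obey a system
\begin{equation}\label{RD}
\pp_t c_i=d_i\Delta c_i+f_i(\bm c),\qquad i=1,\dots,N,
\end{equation}
with constants $d_i>0$ and a no-flux or periodic boundary condition. If $\bm f$ comes from reversible mass action reactions with detailed balance, then \eqref{RD} is a gradient flow of a convex free energy \cite{Mielke,WLLE}. Without diffusion, all trajectories are bounded and none oscillates periodically. Two questions about the full system have received much attention.

The first is to determine when the classical solution is global; see \cite{Pierre} for a survey. For mass conserving systems it is always global if the reactions are at most quadratic \cite{CGV,FMT,Souplet}, or if the $d_i$ are close enough to each other, depending on the order of the reactions \cite{CDF,CMT}. For general networks, Fischer constructed global renormalized solutions and proved weak-strong uniqueness \cite{Fischer15,Fischer17}. Pierre and Schmitt \cite{PS97,PS23} found blow-up in mass dissipating systems whose nonlinearities do not come from reversible chemistry. A recent account of the problem is given in \cite{AKT}.

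The second is to compute the solution with a guaranteed accuracy. Liu, Wang and Wang \cite{LWW} used the fact that reaction and diffusion decrease the same energy to design an operator splitting scheme that is positive and energy stable for all step sizes, and they left its error analysis open. A second order version appears in \cite{LWW2}. For the reaction $\mathsf A+\mathsf B\rightleftharpoons\mathsf C$, an error estimate of optimal order was proved in \cite{LWWW}, with a constant that depends on derivatives of the exact solution. Since the stability of such schemes is unconditional, one would like an estimate for general networks whose constant is determined by the data.

In this paper, we show that neither question has an effective answer. Given any positive rational $d\ne1$, we construct one mass conserving network with detailed balance, in which one species has diffusion coefficient $d$ and all others have coefficient $1$. We also construct a sequence of initial data on the circle,
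\begin{equation}\label{data}
\bm c^n(x,0)=\bar{\bm c}(n)+\bm a\cos x+\bm b\sin x,\qquad n\in\mathbb N,
\end{equation}
with rational coefficients and values between two fixed positive constants. The solution $\bm c^n$ is global if and only if the $n$-th program stops. In that case the first component of $\bm c^n(\cdot,1)$ near $x=0$ lies above or below a fixed gap, according to the output of the program (Theorem~\ref{thm:main}). It follows that global existence is undecidable (Theorem~\ref{thm:undec}). It also follows that, for every numerical method, no computable choice of the resolution achieves a certain fixed accuracy in $L^1$, even if accuracy is demanded only for solutions that are global and smooth (Theorem~\ref{thm:error}). An example of blow-up would leave room for a criterion that separates regular from singular solutions. These theorems exclude every criterion that can be checked by a finite computation.

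The closest earlier result that we know is the theorem of Gra\c ca, Buescu and Campagnolo \cite{GBC} that blow-up is undecidable for general polynomial ordinary differential equations. Mass action kinetics with irreversible reactions is Turing complete \cite{FLBP}, and reachability is undecidable for the Euler equations on a suitable manifold \cite{CMP}. Pour-El and Richards \cite{PR} found a noncomputable solution of the wave equation with computable data of low regularity. None of these constructions respects the constraints of a closed chemical system. Such a system has a finite supply of free energy, and its spatially homogeneous solutions are bounded, so the singularity and the power for an unlimited computation must both be produced by diffusion.

Several ideas are borrowed. A machine that runs ever faster inside its own blow-up was proposed by Tao \cite{Tao} for fluid equations. The encoding of Diophantine equations by elementary functions is due to Richardson \cite{Richardson}, and polynomial flows are compactified for a similar purpose in \cite{CMP}. As in \cite{PS97}, we write down the solution first and find the nonlinearity afterwards. The main difficulty is to do this with finitely many reversible reactions, exactly, and for all times, both near the singularity and near the final equilibrium.

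Section 2 recalls the variational structure and explains the role of catalysts. Section 3 contains the construction, and Section 4 draws the consequences for analysis and computation.

\section{Variational structure and catalysis}

\subsection{Networks with detailed balance}

Consider $M$ reactions $\sum_i\alpha_i^l\mathsf X_i\rightleftharpoons\sum_i\beta_i^l\mathsf X_i$ with nonnegative integer coefficients. The law of mass action gives
\[
r_l(\bm c)=k_l^+\bm c^{\bm\alpha^l}-k_l^-\bm c^{\bm\beta^l},\qquad
\bm f(\bm c)=\sum_{l=1}^M(\bm\beta^l-\bm\alpha^l)\,r_l(\bm c).
\]

\begin{definition}
A network is \emph{admissible} if all $k_l^\pm$ are positive rational numbers, $\sum_i\alpha_i^l=\sum_i\beta_i^l$ for every $l$, and detailed balance holds: there is $\bm c^\infty\in(0,\infty)^N$ with $r_l(\bm c^\infty)=0$ for every $l$.
\end{definition}

We work on $\T=\mathbb R/2\pi\mathbb Z$. Smooth positive data give a unique maximal classical solution of \eqref{RD}. For an admissible network, $\sum_if_i=0$ and the energy-dissipation law reads
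\begin{equation}\label{ED}
\frac{\dd}{\dd t}\int_\T\sum_i c_i\Big(\ln\frac{c_i}{c_i^\infty}-1\Big)\dd x
=-\int_\T\bigg[\sum_i d_i\frac{|\pp_xc_i|^2}{c_i}+\sum_l r_l\ln\Big(1+\frac{r_l}{k_l^-\bm c^{\bm\beta^l}}\Big)\bigg]\dd x\le0 .
\end{equation}

\subsection{Catalytic factors}

Adding the same molecules to both sides of a reaction multiplies its rate by a monomial. This affects neither detailed balance nor the conservation of the number of molecules. We call a nonzero polynomial $\mathsf m(\bm c)$ with nonnegative rational coefficients a \emph{catalytic factor}. Thus, if the rates of an admissible network are multiplied by catalytic factors, the resulting $\bm f$ comes from an admissible network, with one reaction for each monomial.

Two elementary facts will be used to produce such factors.
\begin{enumerate}
\item[(F1)] Let $p$ and $\Sigma\ge0$ be continuous on a compact set, with $p>0$ wherever $\Sigma=0$. Then $p+C\Sigma>0$ for all large $C$.
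\item[(F2)] A rational polynomial that is positive on a box $\prod_i[a_i,b_i]$ with rational corners is a polynomial with nonnegative rational coefficients in the functions $u_i-a_i$ and $b_i-u_i$.
\end{enumerate}
Fact (F2) goes back to Bernstein; see \cite{Handelman} for general polytopes. To prove it on the unit cube, expand the polynomial $p$ in the tensor Bernstein basis of degree $j$. The coefficients are rational and equal $p(\bm i/j)+O(1/j)$, since those of the monomial $u^a$ in one variable are $\binom ia/\binom ja$.

\section{The construction}

Fix a positive rational $d\ne1$ and two disjoint recursively enumerable sets $S_+,S_-\subset\mathbb N$. Write
\[
L=\pp_t-\pp_x^2,\qquad L_d=\pp_t-d\,\pp_x^2 .
\]
All parameters chosen below are rational and independent of the input $n$. The construction has five stages.
\begin{enumerate}
\item \textbf{Search stage.} A flow on a torus looks for a witness that $n\in S_+$ or $n\in S_-$.
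\item \textbf{Scale stage.} This flow, run in the time $-\ln\varrho$, steers a function $\varrho(x,t)$, which tends to zero somewhere exactly when the search fails.
\item \textbf{Read-out stage.} An ignition equation carries the result from the smallest scale to scale one.
\item \textbf{Concentration stage.} We construct three concentrations that behave like a negative power of $\varrho$ and conserve mass. The conversion of one of them into another releases free energy.
\item \textbf{Reaction stage.} This free energy drives catalysts that store all the auxiliary functions, and the catalysts set the rates of all reactions.
\end{enumerate}

\subsection{The search stage}

\begin{theorem}\label{thm:search}
There are a vector field $V$ on a torus $\T^m$ and a function $o:\T^m\to[-5,5]$, both given by trigonometric polynomials with rational coefficients, and points $\bm\varphi^n\in\T^m$ whose cosines and sines are rational functions of $n$ over $\Q$, with the following property. Along the solution of $\dd\bm\varphi/\dd\ell=V(\bm\varphi)$, $\bm\varphi(0)=\bm\varphi^n$, and for each choice of sign,
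\begin{enumerate}
\item[(a)] if $n\notin S_\pm$, then $\pm o\le\frac12$ for all $\ell\ge0$;
\item[(b)] if $n\in S_\pm$, then $\pm o\ge4$ on some interval of length $5$ in $[0,\infty)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Matiyasevich}, there are integer polynomials $P_\pm$ such that $n\in S_\pm$ if and only if $P_\pm(n,\cdot)$ has a zero in $\mathbb Z^{J}$. For $p\ge0$ put
\[
\gamma_j(p)=p\sin(p^{3j}),\qquad j=1,\dots,J.
\]
Every $\bm\gamma^*\in\mathbb R^J$ is a limit point of $\bm\gamma(p)$ as $p\to\infty$. Indeed, given a large $p_0$, the intermediate value theorem gives successively $p_j\ge p_{j-1}$ with $p_j-p_{j-1}=O(p_0^{1-3j})$ and $\gamma_j(p_j)=\gamma_j^*$. Since $\gamma_j'=O(p_0^{3j})$ on $[p_0,p_J]$, we get $\bm\gamma(p_J)=\bm\gamma^*+O(p_0^{-2})$.

To avoid the irrational constant $\pi$, let $\varpi'=2\cos(\varpi/2)$, $\varpi(0)=0$. Then $\varpi$ increases to $\pi$ and $\pi-\varpi\le\pi\cos(\varpi/2)$, so that
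\[
\operatorname{dist}(\gamma_j,\mathbb Z)\le|\sin(\pi\gamma_j)|\le|\sin(\varpi\gamma_j)|+\pi|\gamma_j|\cos(\varpi/2).
\]
For a large integer $C$ define
\[
H_\pm=C(1+n^2+|\bm\gamma|^2)^C\Big[P_\pm(n,\bm\gamma)^2+\sum_j\sin^2(\varpi\gamma_j)+\cos^2(\varpi/2)\Big].
\]
If $n\notin S_\pm$, then $|P_\pm(n,\cdot)|\ge1$ at the integer point nearest to $\bm\gamma$. By the mean value theorem we may therefore fix $C$, independently of $n$, so that $H_\pm\ge3$ for all $p$ in this case. If $n\in S_\pm$, then $\liminf_{p\to\infty}H_\pm=0$.

Collect $n$, $p$, $\varpi$, $H_\pm$, and the cosines and sines of $\varpi/2$, $p^{3j}$ and $\varpi\gamma_j$, in a vector $\bm y\in\mathbb R^m$. It solves an autonomous system $\bm y'=U(\bm y)$, where $U$ is a rational polynomial independent of $n$, and $\bm y(0)$ is a polynomial in $n$. Take an integer $D>\deg U$ and change time by
\[
\frac{\dd p}{\dd\ell}=\prod_i(1+y_i^2)^{-D},\qquad p(0)=0.
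\]
This is a bijection of $[0,\infty)$, and $|\dd H_\pm/\dd\ell|=O(p^{-2})$. Hence, if $n\in S_\pm$, then $H_\pm\le\frac13$ on arbitrarily long $\ell$-intervals.

Finally, set $\varphi_i=2\arctan y_i$. Since $2/(1+y_i^2)=1+\cos\varphi_i$ and $2y_i/(1+y_i^2)=\sin\varphi_i$, the derivative $\dd\bm\varphi/\dd\ell$ is a rational trigonometric polynomial in $\bm\varphi$. So is
\[
o=\frac5{1+H_+^2}-\frac5{1+H_-^2}.
\]
Properties (a) and (b) follow, the latter because $S_+$ and $S_-$ are disjoint.
\end{proof}

\subsection{The scale stage}

Let $0<\nu\le1$ and $0<\epsilon\le\frac1{20}$. We regard $\bm\varphi$ as a function of $\varrho\in(0,1]$ through $\ell=-\ln\varrho$, and define further functions $\omega,\delta,\eta$ of $\varrho$ by
\begin{equation}\label{omega}
\frac{\dd\omega}{\dd\varrho}=\epsilon\Omega,\quad\omega(1)=0,\qquad
\Omega=\frac{4\epsilon\eta}{\epsilon^2+\eta^2}-o(\bm\varphi),\qquad
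\delta=\sin\omega,\qquad\eta=\frac\delta\varrho .
\end{equation}
Since $|\Omega|\le7$, the solution exists on $(0,1]$ and $\cos\omega\ge0.9$. The derivative $\delta'=\epsilon\Omega\cos\omega$ satisfies $|\delta'|\le7\epsilon$. Let $\varrho_*$ be the largest $\varrho$ with $|\eta|=1$, and let $\varrho_*=0$ if there is none.

Space and time enter through
\begin{equation}\label{tauw}
E=\exp(-t/3),\qquad F=E^3,\qquad\tau=1-2F,\qquad w=4\nu F(1-F)\sin x .
\end{equation}
We have $\tau^2+w^4\le1$ for $t\ge0$, because $\tau^2=1-4F(1-F)$. This sum equals $1$ at $t=0$, and it vanishes only for $t=\ln2$ and $\sin x=0$. Put $T_n=\infty$ if $n\in S_+\cup S_-$, and $T_n=\ln2$ otherwise.

\begin{theorem}\label{thm:scale}
If $n\notin S_\pm$, then $\pm\eta<\epsilon$ on $(0,1]$. If $n\in S_\pm$, then $\varrho_*>0$ and $\eta(\varrho_*)=\pm1$. The equation
\begin{equation}\label{rho}
\varrho^2=\tau^2+w^4+\delta(\varrho)^2,\qquad\varrho_*\le\varrho\le1,
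\end{equation}
defines a smooth positive function $\varrho(x,t)$ on $\T\times[0,T_n)$, and
\begin{equation}\label{rhobound}
\max(\varrho_*,|\tau|)\le\varrho\le2(\varrho_*+|\tau|+w^2).
\end{equation}
\end{theorem}

\begin{proof}
The function $Y=\eta/\epsilon$ starts from $0$ and satisfies
\[
\frac{\dd Y}{\dd\ell}=Y-\Big(\frac{4Y}{1+Y^2}-o\Big)\cos\omega .
\]
If $n\notin S_+$, the right side is at most $1-0.9\cdot1.5<0$ at $Y=1$, so $Y<1$. In the same way $Y>-1$ if $n\notin S_-$. Let $n\in S_+$. On the interval in Theorem~\ref{thm:search}(b) we have $\dd Y/\dd\ell\ge-1+0.9\cdot2$, so $Y\ge3$ at its end. From then on $\dd Y/\dd\ell\ge Y-\frac52\ge\frac12$, and $\eta$ reaches $1$. The case $n\in S_-$ is symmetric.

Between $\varrho_*$ and $1$, the function $\varrho^2-\delta^2$ increases from $0$ to $1$, with derivative $2\varrho(1-\eta\delta')\ge\varrho$. Its inverse is smooth on $(0,1]$, and on $[0,1]$ if $\varrho_*>0$. This gives $\varrho(x,t)$. The bounds follow from \eqref{rho} and $|\delta|\le\varrho_*+7\epsilon\varrho$.
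\end{proof}

From now on $\bm\varphi,\omega,\delta,\delta',\eta$ are evaluated at $\varrho(x,t)$.

\subsection{The read-out stage}

Let $P$ be a polynomial with
\begin{equation}\label{P}
0\le P\le1\ \text{ on }[-1,2],\qquad P\le\epsilon\ \text{ on }[-1,2\epsilon],\qquad P\ge\tfrac12\ \text{ on }[3\epsilon,2],
\end{equation}
and consider
\begin{equation}\label{v}
Lv=\kappa\big(F\,P(v+F\eta)-v\big),\qquad v(\cdot,0)=0,\qquad\kappa=1+F^2/\varrho .
\end{equation}
By comparison with constants, $v$ is smooth on $\T\times[0,T_n)$ and $0\le v\le1$. If $T_n=\infty$, then $\kappa$ is bounded and $Lv+v\le\kappa F$, so $v\to0$ uniformly.

\begin{theorem}\label{thm:read}
There is an absolute constant $\epsilon_0>0$ such that the following holds for $\epsilon\le\epsilon_0$. If $n\in S_-$, then $v\le\epsilon$. If $n\in S_+$, then $v(x,1)\ge2\epsilon$ for $|x|\le\frac14$.
\end{theorem}

\begin{proof}
If $n\in S_-$, then $\eta<\epsilon$ and the constant $\epsilon$ is a supersolution.

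Let $n\in S_+$, so that $\eta>-\epsilon$. Put $t'=t-\ln2$ and $p=t'+\varrho_*$, and consider the region $\ln2\le t\le1$, $|x|\le\sqrt p$. There $\frac13\le F\le\frac12$, $t'/2\le\tau\le t'$ and $w^2\le p$. By \eqref{rhobound}, $p/3\le\varrho\le4p$, and hence $\frac1{36}\le p\kappa\le3$. Define
\[
\underline v=v_0\,\vartheta\,U(\hat x),\qquad v_0=\frac1{2000},\qquad\vartheta=\frac{t'}p,\qquad\hat x=\frac x{\sqrt p},\qquad U=(1-\hat x^2)^2 .
\]
It vanishes on the parabolic boundary of the region, and
\begin{equation}\label{sub}
p(L+\kappa)\underline v=v_0\Big[(1-\vartheta)U+\vartheta\big(p\kappa U-\tfrac12\hat xU'-U''\big)\Big]\le9v_0\le\tfrac12p\kappa F .
\end{equation}
Thus $\underline v$ satisfies the subsolution inequality for \eqref{v} wherever $\underline v+F\eta\ge3\epsilon$, and also wherever the bracket in \eqref{sub} is nonpositive. We check that one of these conditions always holds when $\epsilon$ is small.

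If $\vartheta\le\frac12$, then $\varrho\le8\varrho_*$. Since $\delta\ge\varrho_*-7\epsilon\varrho$, we get $\eta\ge\frac18-7\epsilon$ and $F\eta\ge3\epsilon$. Suppose $\vartheta\ge\frac12$. At $\hat x=\pm1$ we have $U=U'=0$ and $U''=8$, so the bracket is negative wherever $U\le U_0$, for an absolute constant $U_0>0$. Where $U\ge U_0$, we have $\underline v+F\eta\ge v_0U_0/2-\epsilon\ge3\epsilon$.

The comparison principle gives $v\ge\underline v$. For $t=1$ and $|x|\le\frac14$ we have $\vartheta\ge\frac15$ and $U\ge\frac12$, so $v\ge v_0/10\ge2\epsilon$.
\end{proof}

\subsection{The concentration stage}

We first describe the functions of the scale stage by polynomial coordinates on a compact set that does not depend on $n$. For an integer $q$ to be chosen, put
\[
s=\varrho^{1/2},\qquad y=\varrho^{1/(2q)},\qquad z=y^2,\qquad\theta=\frac\tau\varrho,\qquad\xi=\frac ws .
\]
The \emph{inner coordinates} are
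\[
s,\ y,\ \theta,\ \xi,\ \eta,\ \cos\omega,\ \sin\omega,\ \cos\varphi_i,\ \sin\varphi_i,\quad
\frac1{\epsilon^2+\eta^2},\quad\frac1{1-\eta\delta'},\quad\frac1{z+F^2},
\]
and the \emph{coordinates} are these together with $E$, $\cos x$ and $\sin x$. Regard them as independent real variables. Let $X$ be the set defined by $|E|\le2$, the equations $\cos^2+\sin^2=1$, the equations defining the three reciprocals, and
\begin{equation}\label{X}
s=y^q,\qquad\tau=s^2\theta,\qquad w=s\xi,\qquad\sin\omega=s^2\eta,\qquad\theta^2+\xi^4+\eta^2=1 .
\end{equation}
On $X_0=X\cap\{s=0\}$ we have $F=\frac12$ and $\sin x=0$. Hence the three denominators do not vanish. Since $s^4=\tau^2+w^4+\sin^2\omega$, the set $X$ is compact. The set $X_0$ does not depend on $q$.

Each $n$ gives a map from $\T\times[0,T_n)$ into $X$. Let $\cR$ be the ring of rational polynomials in the coordinates. We say that a function of $(x,t)$ belongs to $\cR$ if it is given along these maps by one polynomial, the same for all $n$. Statements about its values on $X$ refer to the polynomial obtained in the text.

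Let $D_0=\varrho\,\pp_t$ and $D_1=s\,\pp_x$. Differentiating \eqref{rho} gives $D_j\ln\varrho=e_j$, where
\[
e_0=\frac{\theta\tau_t+2s\xi^3w_t}{1-\eta\delta'},\qquad e_1=\frac{2\xi^3w_x}{1-\eta\delta'} .
\]
Therefore $\varrho\,\pp_x^2=D_1^2-\frac12e_1D_1$, and
\begin{equation}\label{rules}
\begin{aligned}
&D_0\theta=\tau_t-e_0\theta,\qquad D_1\theta=-e_1\theta,\qquad D_0\xi=sw_t-\tfrac12e_0\xi,\qquad D_1\xi=w_x-\tfrac12e_1\xi,\\
&D_js=\tfrac12e_js,\quad D_jy=\tfrac1{2q}e_jy,\quad D_j\eta=e_j(\delta'-\eta),\quad D_j\omega=\epsilon\Omega s^2e_j,\quad D_j\bm\varphi=-e_jV(\bm\varphi).
\end{aligned}
\end{equation}
It follows that $D_0$, $D_1$, $\varrho L$ and $\varrho L_d$ map $E^iz^j\cR$ into itself, for all integers $i\ge0$ and $j$. We shall measure the size of the singularity by
\[
Z=1+\frac{F^2}z,\qquad\zeta=\frac1Z=1-\frac{F^2}{z+F^2}\in1+F\cR .
\]
Note that $z^{-j}\cR=Z^j\cR$ and $\varrho=z^q$, and that $\zeta\ge0$ on $X$, with equality exactly on $X_0$. Since $\tau_t$, $w_t$ and $w_x$ are multiples of $F$, \eqref{rules} also shows that
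\begin{equation}\label{Lg}
Lg\in FZ^q\cR\qquad\text{for every inner coordinate }g .
\end{equation}

\begin{theorem}\label{thm:profile}
One can choose $\nu$, $\epsilon\le\epsilon_0$, integers $q>k\ge2$, and functions $\hat A,\hat B,\hat W\in FZ\cR$ such that
\[
L\hat A+L_d\hat B+L\hat W=0,\qquad\hat J_\pm:=\frac14L\hat W\pm\frac1{2k}L_d\hat B\in FZ^{q+1}\cR,
\]
and $\zeta\hat A$, $\zeta\hat B$, $\zeta\hat W$, $\zeta^{q+1}\hat J_\pm$ are positive on $X_0$.
\end{theorem}

\begin{proof}
Let $h=3\theta-\xi^2(1+\theta)$ and $\Theta=-\ln\varrho+\nu^{-2}h$. We first arrange that
\begin{equation}\label{Theta}
\varrho L\Theta>0\quad\text{on }X_0 .
\end{equation}
Regard $\tau,w,\delta$ for a moment as independent variables, with $\varrho^2=\tau^2+w^4+\delta^2$. Then
\begin{equation}\label{model}
\varrho(\pp_\tau-\nu^2\pp_w^2)\Theta=\nu^{-2}\varrho\,\pp_\tau h+\big(-\theta-\varrho\,\pp_w^2h\big)+\nu^2\varrho\,\pp_w^2\ln\varrho ,
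\end{equation}
and each term is a polynomial on the compact surface $\theta^2+\xi^4+\eta^2=1$. We have
\[
\varrho\,\pp_\tau h=(1+\theta)\big[(3-\xi^2)(1-\theta)+\xi^2\theta\big]\ge1-\theta^2 .
\]
At the two points $\theta=\pm1$ we have $\varrho\,\pp_w^2h=-2(1+\theta)$, so the middle term of \eqref{model} equals $2+\theta\ge1$. By (F1), \eqref{model} is positive for a small $\nu$, which we fix.

On $X_0$ we have $s=0$, $\tau_t=1$, $w_x=\pm\nu$ and $D_1w_x=0$. Hence the polynomial for $\varrho L\Theta$ given by \eqref{rules} reduces there to \eqref{model} if $\delta'$ and $D_1\delta'$ are replaced by zero. Both quantities are $O(\epsilon)$ on $X_0$. For $D_1\delta'$ this follows from
\[
|\pp_\eta\Omega|\,|\delta'-\eta|\le\frac{4\epsilon(7\epsilon+|\eta|)}{\epsilon^2+\eta^2}\le30 .
\]
Thus \eqref{Theta} holds for a small $\epsilon\le\epsilon_0$, which we fix.

Now put
\begin{equation}\label{hats}
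\psi_0=\frac{8F}{1-d}\Big(\frac{w^2}{\nu^2}+(1+d)\tau\Big),\qquad
\hat W=\frac{2F}z\Big(1+\frac h{q\nu^2}\Big),\qquad
\hat A=L_d\frac{\psi_0}z-\hat W,\qquad\hat B=-L\frac{\psi_0}z .
\end{equation}
The conservation law holds because $L$ and $L_d$ commute. We have $\psi_0\in Fs^2\cR$ and $D_jz=e_jz/q$. By \eqref{rules}, the five functions
\[
z\hat A,\qquad z\hat B,\qquad z\hat W,\qquad z\varrho L_d\hat B,\qquad z\varrho L\hat W
\]
are therefore polynomials in $1/q$ with coefficients in $F\cR$ that do not depend on $q$. Their terms of order zero in $1/q$ are
\[
L_d\psi_0-2F,\qquad-L\psi_0,\qquad2F,\qquad-s^2L_dL\psi_0,\qquad-2Fs^2 .
\]
We represent these terms by differentiating $\psi_0$ directly, as a polynomial in $F$ and $\sin x$. On $X_0$ this gives $L_d\psi_0=4$ and $L\psi_0=-4$. The term of order one in $z\varrho L\hat W$ is $2F(\varrho L\Theta-s^2h/\nu^2)/q$. Consequently, on $X_0$,
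\[
(z\hat A,z\hat B,z\hat W)=(3,4,1)+O(q^{-1}),\qquad z\varrho L_d\hat B=O(q^{-1}),\qquad z\varrho L\hat W=q^{-1}\varrho L\Theta+O(q^{-2}).
\]
In view of \eqref{Theta}, it suffices to choose first $k$ and then $q>k$ large.
\end{proof}

We add these profiles to a homogeneous state that relaxes to equilibrium. For $\Gamma\ge1$ and $\mu_1>0$, let
\begin{equation}\label{ABW}
A=1+\Gamma E+\mu_1\hat A,\qquad B=1+\Gamma E+\mu_1\hat B,\qquad W=5\Gamma-2\Gamma E+\mu_1\hat W,\qquad\widetilde W=\frac W{5\Gamma}.
\end{equation}
Then
\begin{equation}\label{mass}
LA+L_dB+LW=0 .
\end{equation}
The fluxes that we have to produce, and the mass action rates at our disposal, are
\[
J_\pm=\frac14LW\pm\frac1{2k}L_dB,\qquad\Phi_0=A-\widetilde W,\qquad\Phi_+=A^{k+1}-B^k\widetilde W,\qquad\Phi_-=AB^k-A^k\widetilde W .
\]
From now on we restrict $X$ to $E\ge-1/(2\Gamma)$. The next result says that the fluxes and the rates have the same sign, and vanish to the same order at equilibrium.

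\begin{theorem}\label{thm:core}
One can choose $\Gamma$ and $\mu_1$ so that the functions
\begin{equation}\label{list}
\zeta A,\quad\zeta B,\quad\zeta W,\quad\frac{\zeta\Phi_0}E,\quad\frac{\zeta^{k+1}\Phi_\pm}E,\quad\frac{\zeta^{q+1}J_\pm}E
\end{equation}
belong to $\Q[E]+E^2\cR$ and are positive on $X$.
\end{theorem}

\begin{proof}
The functions $\zeta A$, $\zeta B$ and $\zeta\widetilde W$ lie in $1+E\Q[E]+E^3\cR$, and
\[
J_\pm=\frac{\Gamma E}6\Big(1\mp\frac1k\Big)+\mu_1\hat J_\pm .
\]
This proves the first assertion.

Choose an open neighborhood $X_1$ of $X_0$ in $X$ on which $\frac12\le E\le1$ and the polynomials in Theorem~\ref{thm:profile} are bounded below by a positive constant. It does not depend on $\Gamma$ or $\mu_1$. On $X_1$, the functions $\zeta A$, $\zeta B$, $\zeta W$ and $\zeta^{q+1}J_\pm$ are positive. Since $5\Gamma-2\Gamma E\le8(1+\Gamma E)$ there, the ratios $\zeta A/\zeta B$, $\zeta B/\zeta A$ and $\zeta W/\zeta A$ are bounded independently of $\Gamma$ and $\mu_1$. We fix $\Gamma$ so large that $\zeta\Phi_0$ and $\zeta^{k+1}\Phi_\pm$ are positive on $X_1$ for all $\mu_1>0$.

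On the compact set $X\setminus X_1$ we have $\zeta>0$. For $\mu_1=0$, the polynomials \eqref{list} are powers of $\zeta$ multiplied by
\[
1+\Gamma E,\quad1+\Gamma E,\quad\Gamma(5-2E),\quad\Gamma+\tfrac25,\quad(1+\Gamma E)^k(\Gamma+\tfrac25),\quad\tfrac\Gamma6(1\mp\tfrac1k),
\]
respectively. They are positive, and they remain so for small $\mu_1>0$.
\end{proof}

We shall have to divide by the rates. Let
\[
\Pi=\zeta(A+\widetilde W)\cdot\frac{\zeta\Phi_0}E\cdot\frac{\zeta^{k+1}\Phi_+}E\cdot\frac{\zeta^{k+1}\Phi_-}E\in\Q[E]+E^2\cR,
\]
and let $\Pi_0>0$ be its constant term. We add $\iota=1/\Pi$ to the coordinates and $\iota\Pi=1$ to the equations, keeping the names $X$ and $\cR$. The set $X$ remains compact. Let
\[
\cC=\Q+E\cR .
\]
We can write $\Pi=\Pi_0+E\Pi_1$ with $\Pi_1\in\cC$. The identity $\iota=\Pi_0^{-1}(1-E\Pi_1\iota)$ shows that $\iota\in\cC$, and then that $\iota-\Pi_0^{-1}\in E\cC$. Moreover $L\Pi$ and $\Pi_x^2$ lie in $E\Q[E]+E^2Z^q\cR\subset EZ^q\cC$, and $L\iota=-\iota^2L\Pi-2\iota^3\Pi_x^2$. Thus
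\begin{equation}\label{iota}
\iota-\Pi_0^{-1}\in E\cC,\qquad L\iota\in EZ^q\cC .
\end{equation}
Each of the four factors of $\Pi$ now has a reciprocal in $\cC$. In particular,
\begin{equation}\label{a}
a:=\frac{A-\widetilde W}{A+\widetilde W}=E\hat a,\qquad\text{where }\hat a,\ \hat a^{-1}\in\cC\text{ are positive on }X .
\end{equation}

\subsection{The reaction stage and the main theorem}

We can now assemble the network.

\begin{theorem}\label{thm:main}
Let $d\ne1$ be a positive rational number, and let $S_+,S_-\subset\mathbb N$ be disjoint recursively enumerable sets. There are an admissible network, in which one species has diffusion coefficient $d$ and all others have coefficient $1$, vectors $\bm a,\bm b\in\Q^N$, a vector $\bar{\bm c}(n)$ of rational functions over $\Q$, and rational numbers $c_-<c_+$ with the following properties. The data \eqref{data} lie between two positive constants independent of $n$, and the maximal classical solution $\bm c^n$ of \eqref{RD} on $\T$ satisfies:
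\begin{enumerate}
\item[(i)] If $n\in S_+\cup S_-$, then $\bm c^n$ is global, smooth and bounded, and it converges uniformly to a positive detailed balance equilibrium.
\item[(ii)] If $n\notin S_+\cup S_-$, then $\bm c^n$ exists on $[0,\ln2)$, and $\|\bm c^n(\cdot,t)\|_\infty\to\infty$ as $t\uparrow\ln2$.
\item[(iii)] For $|x|\le\frac14$, we have $c_1^n(x,1)\ge c_+$ if $n\in S_+$, and $c_1^n(x,1)\le c_-$ if $n\in S_-$.
\end{enumerate}
\end{theorem}

\begin{proof}
We shall choose an integer $K$, a number $\lambda>0$, the polynomial $P$ in \eqref{v}, and a number $\mu_2>0$, in this order.

\smallskip\noindent\textbf{Step 1. The species.}
Let $\chi=\exp(-t/(3K))$, so that $E=\chi^K$. We introduce three kinds of \emph{signals} $u$, each with a relaxation rate $\Lambda_u$:
\begin{enumerate}
\item[(S1)] $u=u_g=\lambda\chi g$ and $\Lambda_u=\gamma Z^q$. Here either $g$ is an inner coordinate and $\gamma=1/(3K)$, or $g\in\{\cos x,\sin x\}$ and $\gamma=1+1/(3K)$.
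\item[(S2)] $u=u_\iota=\lambda(\iota-\Pi_0^{-1})$ and $\Lambda_u=Z^q$.
\item[(S3)] $u=u_*=\lambda v$ and $\Lambda_u=\kappa$.
\end{enumerate}
For each signal, define $b_u$ by
\begin{equation}\label{bu}
Lu=a\,b_u-\Lambda_uu .
\end{equation}
The species are $\mathsf A,\mathsf B,\mathsf W$, with concentrations \eqref{ABW}; a pair $\mathsf Y_u,\bar{\mathsf Y}_u$ for each signal, with concentrations $\mu_2(1+u)$ and $\mu_2(1-u)$; and a pair $\mathsf T,\bar{\mathsf T}$, with concentrations $\chi+\chi_-$ and $\chi_+-\chi$. Here $\chi_-=1/(2\Gamma)$, and $\chi_+>1$ is rational with $\chi_+^K\le2$. The diffusion coefficient of $\mathsf B$ is $d$, and all others are $1$.

\smallskip\noindent\textbf{Step 2. The reactions.}
The reaction $\mathsf T\rightleftharpoons\bar{\mathsf T}$ has the constants $k^\pm=\chi_\pm/(3K(\chi_++\chi_-))$. Its rate is $\chi/(3K)$, as the equations of this pair require. The other reactions have $k^+=1$ and $k^-=1/(5\Gamma)$, and their rates are multiplied by the factors in the last column:
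\begin{equation}\label{table}
\begin{array}{lll}
\text{reaction}&\text{mass action rate}&\text{factor}\\[3pt]
\mathsf A\rightleftharpoons\mathsf W&\Phi_0&J_0/\Phi_0\\[2pt]
(k+1)\mathsf A\rightleftharpoons k\mathsf B+\mathsf W&\Phi_+&J_+/\Phi_+\\[2pt]
\mathsf A+k\mathsf B\rightleftharpoons k\mathsf A+\mathsf W&\Phi_-&J_-/\Phi_-\\[2pt]
\bar{\mathsf Y}_u+\mathsf A\rightleftharpoons\mathsf Y_u+\mathsf W\quad&\mu_2(A+\widetilde W)(a-u)\quad&(\Lambda_u+b_u)/(2A+2\widetilde W)\\[2pt]
\mathsf Y_u+\mathsf A\rightleftharpoons\bar{\mathsf Y}_u+\mathsf W&\mu_2(A+\widetilde W)(a+u)&(\Lambda_u-b_u)/(2A+2\widetilde W)
\end{array}
\end{equation}
where
\[
J_0=J_++J_--\mu_2\sum_u(\Lambda_ua-b_uu).
\]
Every reaction preserves the number of molecules. All of them are balanced at the positive state $A=B=1$, $W=5\Gamma$, $u=0$, $\chi=0$.

Together, the last two reactions produce $\mathsf Y_u$ and consume $\bar{\mathsf Y}_u$ at the rate $\mu_2(ab_u-\Lambda_uu)=\mu_2Lu$. They convert $\mathsf A$ into $\mathsf W$ at the rate $\mu_2(\Lambda_ua-b_uu)$, which is compensated in $J_0$. Hence $\mathsf W$ is produced at the total rate $2(J_++J_-)=LW$, and $\mathsf B$ at the rate $k(J_+-J_-)=L_dB$. By \eqref{mass}, $\mathsf A$ is produced at the rate $LA$.

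The concentrations therefore solve \eqref{RD} for an admissible network, provided that each factor in \eqref{table} equals a catalytic factor $\mathsf m(\bm c)$ that does not depend on $n$. This is proved in Steps 3--5.

\smallskip\noindent\textbf{Step 3. The form of the factors.}
For (S1), the relations \eqref{Lg} and $Z^q-1\in FZ^q\cR$ give
\[
Lu+\Lambda_uu=\lambda\chi FZ^q(R_1+\gamma R_2),
\]
with $R_1,R_2\in\cR$ depending only on $g$; for $g=\cos x$ or $\sin x$ we have $R_1=0$. By \eqref{a},
\[
\zeta^qb_u=\lambda\chi\,E^2\hat a^{-1}(R_1+\gamma R_2),\qquad
\zeta^qb_uu/E=\lambda^2\chi^2\,E\hat a^{-1}g\,(R_1+\gamma R_2).
\]
For (S2), \eqref{iota} gives $\zeta^qb_u\in\lambda\cC$ and $\zeta^qb_uu/E\in\lambda^2\cC$. For (S3), the function $\zeta^q\kappa=\zeta^q+F^2(z+F^2)^{-q}$ belongs to $\cC$ and is positive on $X$, and
\[
\zeta^qb_u=\lambda E^2\hat a^{-1}(\zeta^q\kappa)\,P(u_*/\lambda+F\eta),\qquad F\eta\in\cC .
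\]
Together with Theorem~\ref{thm:core}, these formulas show that each factor in \eqref{table} has the form
\begin{equation}\label{form}
Z^jp,\qquad j\in\{q,\ q-k,\ q-1\}.
\end{equation}
Here $p$ is a rational polynomial in $\chi$, $u_*$ and the elements of a finite subset $\cC_0$ of $\cC$, and $u_*$ occurs only in terms that contain the factor $E$. The set $\cC_0$ does not depend on $K$, $\lambda$, $P$ or $\mu_2$. We include in it the element $p_Z=[\zeta(A+\widetilde W)]^{-1}$.

\smallskip\noindent\textbf{Step 4. The parameters.}
Choose $K$ larger than the degrees of all elements of $\cC_0$ and of all equations defining $X$. Let $X'$ be the compact set of triples consisting of a point of $X$, a number $\chi\in[-\chi_-,\chi_+]$ with $\chi^K=E$, and a number $u_*\in[-1,1]$.

On $X'$ each $\zeta^q\Lambda_u$ is positive and $|F\eta|\le8$. Suppose that
\begin{equation}\label{P2}
0\le P\le1\quad\text{on }[-8-1/\lambda,\ 8+1/\lambda].
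\end{equation}
Then $|\zeta^qb_u|\le C\lambda$ on $X'$, with $C$ independent of $\lambda$ and $P$. Choose $\lambda\le\frac12$ so small that $C\lambda<\zeta^q\Lambda_u$ on $X'$ for all signals, and that the signals (S1) and (S2) are bounded by $\frac12$ in absolute value. By the Weierstrass theorem, there is a rational polynomial $P$ with \eqref{P} and \eqref{P2}. Finally, choose $\mu_2$ so small that
\[
\frac{\zeta^{q+1}J_0}E=\frac{\zeta^{q+1}(J_++J_-)}E-\mu_2\zeta\sum_u\Big(\zeta^q\Lambda_u\hat a-\frac{\zeta^qb_uu}E\Big)>0\quad\text{on }X'.
\]
Now $p_Z$ and every $p$ in \eqref{form} are positive on $X'$.

\smallskip\noindent\textbf{Step 5. The factors are catalytic.}
Let $\bm u$ be the vector of all signals, and substitute
\begin{equation}\label{subst}
E=\chi^K,\qquad g=\frac{u_g}{\lambda\chi},\qquad\iota=\Pi_0^{-1}+\frac{u_\iota}\lambda .
\end{equation}
By the choice of $K$, each element of $\cC_0$ becomes a polynomial in $\Q+\chi\,\Q[\chi,\bm u]$. The same is then true of every $p$ in \eqref{form}. Each equation defining $X$, multiplied by $E$, also becomes a polynomial in $(\chi,\bm u)$. Let $\Sigma$ be the sum of the squares of these last polynomials.

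Let $p$ be $p_Z$ or one of the polynomials in \eqref{form}, and consider a zero of $\Sigma$ in the box
\[
-\chi_-\le\chi\le\chi_+,\qquad-1\le u\le1\quad\text{for all signals }u .
\]
If $\chi\ne0$, then \eqref{subst} defines a point of $X'$, so $p>0$ at this zero. If $\chi=0$, then $p$ equals its constant term. This is positive, because it is the value of $p$ on the nonempty set $X'\cap\{\chi=0\}$.

By (F1), $p+C\Sigma$ is positive on the box for a large integer $C$. By (F2), it is a polynomial with nonnegative rational coefficients in $\chi+\chi_-$, $\chi_+-\chi$ and the functions $\mu_2(1\pm u)$, all of which are concentrations. Along our solutions $\Sigma=0$, for every $n$. Hence $p$ equals a catalytic factor. So does $Z=(A+\widetilde W)p_Z$, and therefore so does $Z^jp$, since $j\ge0$. This completes the construction of the network.

\smallskip\noindent\textbf{Step 6. Properties of the solutions.}
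The concentrations are smooth and positive on $\T\times[0,T_n)$, so they form the classical solution with their initial values. At $t=0$ we have $\chi=E=\varrho=1$, $w=\omega=v=0$ and $\bm\varphi=\bm\varphi^n$. The function $\psi_0/z$ depends on $x$ only through $w^2$, which vanishes to second order at $t=0$. By \eqref{hats}, the initial values of $A$, $B$, $W$ and $\iota$ are thus independent of $x$, like those of the inner coordinates. All of them are rational functions of $n$ over $\Q$. Only the signals of $\cos x$ and $\sin x$ depend on $x$, so the data have the form \eqref{data}. Their uniform bounds follow from $Z=2$, Theorem~\ref{thm:core} and $|u|\le\frac12$.

By Theorem~\ref{thm:core}, $A$, $B$ and $W$ are comparable to $Z=1+F^2\varrho^{-1/q}$. If $n\in S_+\cup S_-$, then $\varrho\ge\varrho_*>0$ and the solution is bounded. As $t\to\infty$, the functions $E$, $\chi$, $\hat A$, $\hat B$, $\hat W$ and all signals tend to zero, which proves (i). Otherwise $\varrho_*=0$, and \eqref{rhobound} gives $\varrho(0,t)\le2|\tau|\to0$ as $t\uparrow\ln2$, which proves (ii). Finally, let $\mathsf Y_{u_*}$ be the first species. Then (iii) is Theorem~\ref{thm:read}, with $c_-=\mu_2(1+\lambda\epsilon)$ and $c_+=\mu_2(1+2\lambda\epsilon)$.
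\end{proof}

\begin{remark}
The hypothesis $d\ne1$ is necessary. If all diffusion coefficients are equal, then $\sum_ic_i$ solves the heat equation, and every solution is bounded in terms of its data. The theorem also fails for networks of order at most two, whose solutions are global \cite{FMT}. On the other hand, it holds on tori of every dimension, since the data may be taken independent of the other variables.
\end{remark}

\section{Consequences for analysis and computation}

Fix a standard numbering of the programs without input. Let $S_+$ be the set of programs that stop with output $0$, and $S_-$ the set of those that stop with another output. Their union is not decidable. Moreover, no decidable set $S$ contains $S_+$ and is disjoint from $S_-$. Otherwise the recursion theorem \cite{Rogers} would give a program that prints $1$ if its own number is in $S$ and $0$ if it is not, which is absurd. In this section we use the network that Theorem~\ref{thm:main} assigns to these sets.

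\subsection{Global existence}

\begin{theorem}\label{thm:undec}
For every positive rational $d\ne1$ there is an admissible network, with diffusion coefficients in $\{1,d\}$, for which no algorithm solves the following problem. Given positive initial data that are trigonometric polynomials of degree at most one with rational coefficients, decide whether the classical solution of \eqref{RD} on $\T$ is global. The same holds for the problem of deciding whether it exists up to time $1$.
\end{theorem}

\begin{proof}
The coefficients in \eqref{data} can be computed from $n$. By Theorem~\ref{thm:main}(i) and (ii), either algorithm would decide $S_+\cup S_-$.
\end{proof}

\begin{remark}
Let $n$ be the number of a program that searches for a contradiction in ZFC. Then $\bm c^n$ blows up if and only if ZFC is consistent. In the same way, every statement that says that a program never stops, such as the Goldbach conjecture, is equivalent to the blow-up of one solution of this system.
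\end{remark}

\subsection{Error control}

By a \emph{numerical method} we mean any rule that assigns to the data \eqref{data} and a resolution $j\in\mathbb N$ an approximation $\bm c^{n,j}\in L^1(\T)$ of the solution at time $1$. We assume only that $\int_{-1/4}^{1/4}c_1^{n,j}\,\dd x$ can be computed from $n$ and $j$ to any prescribed precision. The method may be implicit, adaptive and of any order.

\begin{theorem}\label{thm:error}
Let $\varepsilon_*=(c_+-c_-)/8$. For every numerical method and every computable function $j:\mathbb N\to\mathbb N$, there are infinitely many $n$ for which the solution $\bm c^n$ is global, smooth and bounded, and yet
\[
\big\|c_1^{n,j(n)}-c_1^n(\cdot,1)\big\|_{L^1(\T)}\ge\varepsilon_* .
\]
\end{theorem}

\begin{proof}
Suppose that the error is less than $\varepsilon_*$ for all but finitely many $n\in S_+\cup S_-$. Compute a rational number $I_n$ within $\varepsilon_*$ of $\int_{-1/4}^{1/4}c_1^{n,j(n)}\,\dd x$. By Theorem~\ref{thm:main}(iii), the exact integral is at least $c_+/2$ for $n\in S_+$ and at most $c_-/2$ for $n\in S_-$. After finitely many corrections, the decidable set $\{n:I_n>(c_++c_-)/4\}$ therefore contains $S_+$ and is disjoint from $S_-$. This is impossible.
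\end{proof}

The data \eqref{data} are bounded in every $C^k$ norm and bounded away from zero. Taking $j$ constant, we see in particular that no method has an $L^1$ error bound that tends to zero with the mesh size and depends only on the network and on such bounds for the data.

\begin{remark}
The splitting scheme of \cite{LWW}, with $j$ cells, $\Delta t=1/j$ and piecewise constant interpolation, is a numerical method in this sense. At each mesh point, its reaction stage minimizes a strictly convex and coercive function of the reaction trajectories $\bm R$. The logarithms give this function the slope $-\infty$ at the boundary of its domain, in the direction of the interior point $\bm R=0$. The minimizer is thus an interior, nondegenerate critical point, and it can be computed to any precision. The diffusion stage is an invertible linear system. Theorem~\ref{thm:error} shows that the dependence on the exact solution in estimates such as that of \cite{LWWW} cannot be replaced, for general networks, by any computable function of the data.
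\end{remark}

\section{Summary}

We have constructed a closed, mass conserving reaction network with detailed balance whose reaction-diffusion system carries out an arbitrarily long computation in a fixed time. One species with a different diffusion coefficient is enough. For this network, global existence is undecidable, and no numerical method has a computable a priori error bound, although every classical solution satisfies the energy-dissipation law \eqref{ED}.

The network is large and its reactions have high order, and we have not tried to reduce either. The solutions are exact, and no stability under perturbation of the data is claimed. Our theorems concern a network together with its initial data. They leave open whether one can decide that all solutions of a given network are global, and whether undecidability already occurs for reactions of order three.

\end{document}
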